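# Using a geometric lens to find sparse weighted distance preservers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given an $n$-vertex graph and $p$ pairs of vertices, a *distance preserver* is a subgraph that retains the exact distance of every pair. For undirected weighted graphs, Coppersmith and Elkin [SIDMA '06] proved that $O(\min\{n+n^{1/2}p,\,np^{1/2}\})$ edges suffice and that $\Omega(n+n^{2/3}p^{2/3})$ can be necessary. For polynomially bounded integer weights, we close this 20-year-old gap up to a factor $O(\log^2 n)$ by showing that the lower bound is the right one. The proof is a crossing lemma for shortest paths, built on the distance coordinates that Bentert, Nichterlein, Renken, and Zschoche used for disjoint shortest paths. We also obtain polynomial improvements, not known to be tight, for directed graphs and for arbitrary positive real weights.

## 1 Introduction

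Finding a sparse subgraph that keeps prescribed distances is a basic task in network design. We study the following version, introduced by Coppersmith and Elkin [8].

> **Distance Preserver**
> **Input:** An $n$-vertex graph $G$ with positive edge weights $w$, and pairs $(s_i,t_i)_{i\in[p]}$ with $t_i$ reachable from $s_i$.
> **Task:** Find a sparse subgraph $H$ with $\operatorname{dist}_H(s_i,t_i)=\operatorname{dist}_G(s_i,t_i)$ for each $i\in[p]$.

The main question is how many edges are needed in the worst case. For undirected weighted graphs, Coppersmith and Elkin proved the upper bound $O(\min\{n+n^{1/2}p,\,np^{1/2}\})$ and the lower bound $\Omega(n+n^{2/3}p^{2/3})$. The latter comes from extremal configurations for the Szemerédi–Trotter theorem [13]. For directed weighted graphs, the known upper bound is $O(\min\{n+n^{2/3}p,\,np^{1/2}\})$ [5, 8]. For $p=n$, the answer thus lies between $n^{4/3}$ and $n^{3/2}$ in both settings.

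These upper bounds use only *consistency*: shortest paths can be chosen so that no two of them meet, separate, and meet again. Consistency alone cannot give more [6, 10]. Bodwin [4] found further restrictions on systems of shortest paths, but they have not led to smaller preservers.

More is known for unit weights. For undirected graphs, Bodwin and Vassilevska Williams [6] proved the bound $O(n^{2/3}p^{2/3}+np^{1/3})$. Very recently, Chen, Chen, Tan, and Yang [7] proved $O(n^{8/9}p^{4/9})$ for $n^{1/2}\le p\le n$. For directed graphs, Hoppenworth, Xu, and Xu [10] proved $\tilde O(n+n^{5/6}p^{2/3})$. They observed that no known bound for weighted graphs beats consistency, and asked whether this is possible [10, Open Question 1]. To our knowledge, this was open even for polynomially bounded weights.

A preserver is *minimal* if no edge can be deleted from it. Greedy deletion finds one in polynomial time. Our main result is a Szemerédi–Trotter bound for minimal preservers.

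**Theorem 1.** *In an undirected graph with weights in $\{1,\dots,W\}$, every minimal preserver has*
$$O\big(n\log(2W)+(np\log n)^{2/3}\log^{4/3}(2W)\big)$$
*edges. The same holds in directed acyclic graphs (DAGs), with $W$ replaced by $n^2W$.*

For $W=n^{O(1)}$ and $p\ge n^{1/2}$, this is $O(n^{2/3}p^{2/3}\log^2n)$, which is optimal up to the logarithmic factor. For smaller $p$, the answer is $\Theta(n)$ [8]. The exponents remain optimal as long as the weights have $n^{o(1)}$ bits.

A reduction from [10] carries a weaker bound over to all directed graphs.

**Theorem 2.** *In a directed graph with weights in $\{1,\dots,W\}$, every minimal preserver has at most $(n+n^{3/4}p^{3/4}+n^{1/2}p)\cdot\log^{O(1)}(2nW)$ edges.*

For polynomial weights and $n^{1/3+\varepsilon}\le p\le n^{1-\varepsilon}$, this improves polynomially on all directed bounds above, including the one for unit weights.

For unrestricted weights we do not reach the lower bound, but we do answer the question from [10].

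**Theorem 3.** *In a directed or undirected graph with arbitrary positive real weights, every minimal preserver has $\tilde O(n^{12/13}p^{7/13}+np^{2/5})$ edges.*

This beats consistency for $n^{5/9+\varepsilon}\le p\le n^{2-\varepsilon}$ in directed graphs, and for $n^{11/12+\varepsilon}\le p\le n^{2-\varepsilon}$ in undirected graphs. At $p=n$, it gives $\tilde O(n^{19/13})$.

Section 2 outlines the approach. Section 3 studies two paths and Section 4 studies many. We prove Theorems 1 and 2 in Section 5 and Theorem 3 in Section 6. Section 7 checks that the known lower bound needs only polynomial weights.

**Preliminaries.** Graphs are simple, $n\ge2$, and $k:=\lfloor\log_2n\rfloor+1$. The notation $\tilde O$ hides powers of $\log n$. We write $P[u,v]$ for the subpath of $P$ from $u$ to $v$. A function *varies by at most $c$* on a set if any two of its values there differ by at most $c$.

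We fix a minimal preserver $H$ with $m$ edges and measure all distances in $H$. For each $i$, we fix a shortest $s_i$-$t_i$-path $P_i$ in $H$. By minimality, each edge $e$ has an index $i$ such that *every* shortest $s_i$-$t_i$-path contains $e$. As in [6], we label $e$ with one such index, called its *color*. The *$i$-th coordinate* of a vertex $v$ is $\varphi_i(v):=\operatorname{dist}(s_i,v)$.

**Observation 4.** *Let $uv$ be an edge of color $i$ that $P_i$ traverses from $u$ to $v$. Every other edge $xv$ (entering $v$, if $H$ is directed) satisfies $\varphi_i(v)<\varphi_i(x)+w(xv)$.*

*Proof.* Otherwise, a shortest $s_i$-$x$-path, the edge $xv$, and $P_i[v,t_i]$ form a shortest $s_i$-$t_i$-path. It enters $v$ from $x\ne u$, and $\varphi_i$ increases strictly along it. Hence it avoids $uv$, contradicting the choice of the color. ∎

## 2 The Main Ideas behind the Upper Bound

Székely's proof [12] of the Szemerédi–Trotter theorem has three ingredients:

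1. Two lines cross at most once.
2. A graph drawn without crossings has linearly many edges.
3. Sampling vertices turns the second fact into a lower bound of order $m^3/n^2$ on the number of crossings.

Our graph comes with no drawing, so we need substitutes for the first two.

**Two paths.** Bentert, Nichterlein, Renken, and Zschoche [2] place each vertex $v$ at the point $(\varphi_i(v))_i$ and compare two paths in the projection to their own two coordinates. There the paths cross at most once, because $\varphi_i-\varphi_j$ never decreases along $P_i$ and never increases along $P_j$. This is our substitute for the first ingredient. Differences of two distances also appear in a pigeonhole argument in [6].

**Many paths.** Each pair of paths has its own projection, so Euler's formula is unavailable. Instead, we take a short cycle whose edges alternate in direction and consider the heavier of its two perfect matchings. We show that two edges of this matching *almost cross*. This means that the change of $\varphi_i-\varphi_j$ along one of them is, up to a logarithmic factor, as large as the gap between them. By monotonicity, two paths can almost cross only a few times at each order of magnitude. This is where we use integral weights.

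**Directions.** The last count fails if two paths run side by side in opposite directions, in which case we must reverse one of them. So we attach a sign to each pair of nearby paths. We then show that these signs are compatible with each other, except close to the places where two paths first or last come near.

## 3 The Geometry of Two Nearby Paths

In Sections 3 and 4, the graph $H$ is undirected and connected, and its weights are integers. Fix a power of two $\lambda\ge1$ and set
$$E_\lambda:=\{e\mid \lambda\le w(e)<2\lambda\},\qquad \rho:=4k\lambda .$$

### 3.1 Coordinates and Shadows

We have $|\varphi_i(u)-\varphi_i(v)|\le\operatorname{dist}(u,v)$ for all vertices $u,v$, with equality if both lie on $P_i$. This gives the monotonicity used in [2], for either direction of the second path.

**Observation 5.** *Let $\sigma\in\{-1,1\}$ and $g=\varphi_i-\sigma\varphi_j$. On $P_i$, the function $g$ is nondecreasing in $\varphi_i$. On $P_j$, it is nonincreasing in $\sigma\varphi_j$. Moreover, $|g(u)-g(v)|\le2\operatorname{dist}(u,v)$ for all vertices $u,v$.*

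We next isolate the part of one path that runs alongside another.

**Definition 6.** Suppose that some vertex of $P_i$ is within distance $\rho$ of $P_j$. The *shadow* $S_{ij}$ is the smallest subpath of $P_i$ containing all such vertices. A vertex of $S_{ij}$ is *deep* in $S_{ij}$ if its distance to each end of $S_{ij}$ exceeds $16\rho$.

The two paths may be far apart in the middle of their shadows. Nevertheless, their projections stay close to one diagonal line.

**Lemma 7.** *Whenever $S_{ij}$ is defined, there is a sign $\sigma_{ij}=\sigma_{ji}\in\{-1,1\}$, with $\sigma_{ii}=1$, such that*
$$g_{ij}:=\varphi_i-\sigma_{ij}\varphi_j$$
*varies by at most $8\rho$ on $S_{ij}\cup S_{ji}$.*

*Proof.* The case $i=j$ is trivial. Since $g_{ji}=\pm g_{ij}$, it suffices to treat $i<j$. Let $u$ and $u'$ be the first and last vertex of $S_{ij}$. Choose $x,x'\in P_j$ within distance $\rho$ of $u$ and $u'$, respectively. Then
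$$|\varphi_j(u')-\varphi_j(u)|\ge\operatorname{dist}(x,x')-2\rho\ge\operatorname{dist}(u,u')-4\rho .$$
Choose $\sigma_{ij}$ with $\sigma_{ij}(\varphi_j(u')-\varphi_j(u))\ge0$, and write $g=g_{ij}$. Then $g(u')-g(u)\le4\rho$. By Observation 5, $g$ maps $S_{ij}$ into $[g(u),g(u)+4\rho]$.

Each end of $S_{ji}$ is within distance $\rho$ of a vertex of $P_i$, and that vertex belongs to $S_{ij}$. So $g$ maps both ends into $[g(u)-2\rho,g(u)+6\rho]$. As $g$ is monotone on $P_j$, it maps all of $S_{ji}$ into this interval. ∎

We fix these signs for the rest of Sections 3 and 4.

### 3.2 Conflicts

The following notion replaces a crossing of two edges.

**Definition 8.** Let $e,f\in E_\lambda$ have colors $i$ and $j$, possibly equal. They are *close* if they share no vertex and each end of $e$ is within distance $\rho$ of each end of $f$. In this case, $e$ lies on $S_{ij}$ and $f$ lies on $S_{ji}$. Their *jump* $J$ is the larger of the absolute changes of $g_{ij}$ along $e$ and along $f$.

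Two close edges form a *conflict* if at least one of the following holds:

- **(A)** An end of $e$ is not deep in $S_{ij}$, or an end of $f$ is not deep in $S_{ji}$.
- **(B)** We have $J>0$, and $g_{ij}$ varies by at most $2kJ$ on the four ends of $e$ and $f$.

The definition is symmetric in $e$ and $f$. We now show that each pair of paths causes few conflicts.

**Lemma 9.** *There are $O(p^2k^2\log(2\lambda))$ conflicts.*

*Proof.* Fix an ordered pair $(i,j)$ of colors for which $S_{ij}$ is defined, and write $g=g_{ij}$ and $\sigma=\sigma_{ij}$. The edges of color $j$ that are close to a given edge lie on a subpath of $P_j$ of length at most $2\rho$. So there are at most $2\rho/\lambda=8k$ of them.

Only $O(\rho/\lambda)=O(k)$ edges of $E_\lambda$ on $S_{ij}$ have an end that is not deep. Summing over $(i,j)$ gives $O(p^2k^2)$ conflicts of type (A).

In a conflict of type (B), the jump is an integer with $1\le J<4\lambda$. Fix a power of two $Q$ with $1\le Q\le2\lambda$. Consider the type-(B) conflicts with colors $(i,j)$ in which $Q\le J<2Q$ and the jump is attained by the edge of color $i$. Let $e_1,\dots,e_N$ be the distinct edges that occur in this role, in their order on $P_i$. It suffices to show that $N<40k$.

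Suppose that $N\ge40k$. Let $u$ be the first vertex of $e_1$ and $u'$ the last vertex of $e_N$. Let $x$ be an end of an edge that forms such a conflict with $e_1$, and define $x'$ likewise for $e_N$. By Lemma 7,
$$\sigma\varphi_j(u')-\sigma\varphi_j(u)=\operatorname{dist}(u,u')-\big(g(u')-g(u)\big)\ge N\lambda-8\rho\ge2\rho .$$
The vertices $x$ and $x'$ are within distance $\rho$ of $u$ and $u'$, respectively. Hence $\sigma\varphi_j(x')\ge\sigma\varphi_j(x)$, and Observation 5 gives $g(x')\le g(x)$.

Along $P_i$, the function $g$ never decreases, and it gains at least $Q$ on each of $e_1,\dots,e_N$. Together with (B), this yields
$$NQ\le g(u')-g(u)\le|g(u')-g(x')|+|g(x)-g(u)|\le8kQ,$$
a contradiction. ∎

## 4 The Geometry of Many Nearby Paths

We now prove that conflict-free edge sets are sparse. The first step is to make the pairwise signs fit together.

### 4.1 Compatible Directions

**Lemma 10.** *Let $v_1,v_2,v_3$ be vertices of $P_{i_1},P_{i_2},P_{i_3}$, respectively, at pairwise distance at most $\rho$. Suppose that $v_a$ is deep in $S_{i_ai_b}$ for all $a\ne b$. Then $\sigma_{i_1i_2}\sigma_{i_1i_3}\sigma_{i_2i_3}=1$.*

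*Proof.* The claim is immediate if two of the colors coincide. Otherwise, rename the colors $1,2,3$.

Let $L$ be the smallest distance from $v_a$ to an end of $S_{ab}$, over all $a\ne b$. Then $L>16\rho$, and each $S_{ab}$ extends at least $L$ from $v_a$ in both directions. By symmetry, assume that $L=\operatorname{dist}(v_2,z)$ for an end $z$ of $S_{23}$. Then $z$ also lies on $S_{21}$.

Choose $z'\in P_3$ within distance $\rho$ of $z$. We have $\operatorname{dist}(v_3,z')\le L+2\rho$, so $z'$ is within distance $2\rho$ of $S_{31}$. Thus $z$ is within distance $3\rho$ of $S_{31}$, while $v_2$ is within distance $\rho$ of $v_3\in S_{31}$.

Set $\Delta_a:=\varphi_a(z)-\varphi_a(v_2)$. Lemma 7 and the last part of Observation 5 give
$$|\Delta_1-\sigma_{12}\Delta_2|\le8\rho,\qquad|\Delta_3-\sigma_{23}\Delta_2|\le8\rho,\qquad|\Delta_1-\sigma_{13}\Delta_3|\le8\rho+2(3\rho+\rho).$$
Since $|\Delta_2|=L$, it follows that $|\sigma_{12}-\sigma_{13}\sigma_{23}|\cdot L\le32\rho<2L$. Hence $\sigma_{12}=\sigma_{13}\sigma_{23}$. ∎

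### 4.2 Conflict-Free Graphs

The next statement takes the place of Euler's formula.

**Proposition 11.** *A graph with $N$ vertices whose edges belong to $E_\lambda$ and contain no conflict has at most $40N$ edges.*

*Proof.* Suppose that it has more edges. We find a short alternating cycle and then a conflict on this cycle.

*Step 1: A dense part of small diameter.* Pass to a subgraph of minimum degree at least $40$. In it, let $B_r$ be the set of vertices reachable from a fixed vertex by at most $r$ edges. Take the least $r$ with $|B_{r+1}|\le2|B_r|$, and put $B:=B_{r+1}$.

Since $2^r\le n$, we have $r+1\le k$. So the vertices of $B$ are at pairwise distance at most $4k\lambda=\rho$, and any two vertex-disjoint edges of the subgraph inside $B$ are close. Moreover, $B$ spans at least $20|B_r|\ge10|B|$ edges.

*Step 2: An alternating cycle.* Choose one of these edges, $e_0$, and let $h$ be its color. Discard all edges that meet $e_0$. At least $8|B|$ edges remain. For a remaining edge $e$ of color $i$, define
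$$\psi_e:=\sigma_{hi}\varphi_i ,$$
and direct $e$ so that $\psi_e$ increases by $w(e)$ along it.

Split $B$ at random into a left and a right side. Each edge points from left to right with probability $1/4$, so some split has at least $2|B|$ such edges. These edges contain a subgraph of minimum degree at least $3$. As $2^k>n$, they contain a cycle $C$ with at most $2k$ edges.

*Step 3: A conflict.* For edges $e,f$ of $C$, with $f$ directed from $x$ to $y$, define the *slack*
$$c_e(f):=w(f)-\big(\psi_e(y)-\psi_e(x)\big)\ge0 .$$
We have $c_e(e)=0$. Split $C$ into perfect matchings $M$ and $M'$ with $w(M)\ge w(M')$. They have the same tails and the same heads. Hence, for each $e$,
$$\sum_{f\in M'}c_e(f)-\sum_{f\in M}c_e(f)=w(M')-w(M)\le0 .$$
Let $\mu:=\max_{e,f\in M}c_e(f)$. Since $|M|\le k$, we obtain
$$\sum_{f\in C}c_e(f)\le2k\mu\qquad\text{for every }e\in M. \tag{1}$$

We claim that $\mu>0$. Take any $e\in M$, say of color $i$. Let $v$ be its end with the larger $i$-th coordinate, and let $xv$ be the other edge of $C$ at $v$. Both edges point towards $v$ if $\sigma_{hi}=1$, and both point away from $v$ otherwise. In either case, $c_e(xv)=w(xv)+\varphi_i(x)-\varphi_i(v)$. This is positive by Observation 4, so (1) proves the claim.

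Now choose $e,f\in M$ with $c_e(f)=\mu$, and let $i,j$ be their colors. As $\mu>0$, these edges are distinct and hence vertex-disjoint. The edges $e_0,e,f$ are pairwise close, and no two of them satisfy (A). Lemma 10 gives $\sigma_{hi}\sigma_{hj}=\sigma_{ij}$, and therefore
$$\psi_e-\psi_f=\pm g_{ij}.$$

Along an edge $a$ of $C$, the function $\psi_e-\psi_f$ changes by $c_f(a)-c_e(a)$. For $a=f$ this equals $-\mu$, so the jump of $e$ and $f$ is at least $\mu$. By (1), the absolute changes around $C$ sum to at most $4k\mu$. Thus $g_{ij}$ varies by at most $2k\mu$ on $C$. So $e$ and $f$ satisfy (B), a contradiction. ∎

## 5 The Upper Bounds: Counting Conflicts

We combine Lemma 9 and Proposition 11 by the sampling argument from the proof of the crossing lemma due to Chazelle, Sharir, and Welzl (see [1]).

*Proof of Theorem 1.* We may treat the components of $H$ separately. Indeed, if they have $n_c$ vertices and $p_c$ pairs, then $\sum_c(n_cp_c)^{2/3}\le(np)^{1/6}\sum_c(n_cp_c)^{1/2}\le(np)^{2/3}$. So let $H$ be connected.

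Fix $\lambda\le W$. Let $m_\lambda:=|E_\lambda|$, and let $X$ be the number of conflicts. Suppose that $m_\lambda\ge80n$, and keep each vertex independently with probability $q:=80n/m_\lambda$. An edge survives with probability $q^2$. A conflict involves four distinct vertices and survives with probability $q^4$.

Delete one edge from each surviving conflict and apply Proposition 11. Taking expectations gives
$$q^2m_\lambda-q^4X\le40qn=\tfrac12q^2m_\lambda .$$
Hence $m_\lambda^3\le12800\,n^2X$. By Lemma 9, we have in every case
$$m_\lambda=O\big(n+(npk)^{2/3}\log^{1/3}(2W)\big).$$
Summing over the at most $\log_2(2W)$ values of $\lambda$ proves the undirected bound.

For a DAG we use the reweighting from [10]. Let $\tau$ number the vertices $1,\dots,n$ in topological order. Give each edge $(u,v)$ the weight $w(uv)+nW(\tau(v)-\tau(u))\le n^2W$, and forget its direction.

Every directed $s_i$-$t_i$-path had length below $nW$ and gains exactly $nW(\tau(t_i)-\tau(s_i))$. A path that uses an edge backwards gains at least $2nW$ more. So the shortest $s_i$-$t_i$-paths are unchanged, and $H$ becomes a minimal undirected preserver. ∎

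For general directed graphs we follow the reduction of Hoppenworth, Xu, and Xu [10]. We include the argument because we need to control the weights it creates.

*Proof of Theorem 2.* Let $U_i$ be the set of heads of edges of color $i$. The edges entering a vertex have distinct colors. So $\sum_i|U_i|=m$, and the Cauchy–Schwarz inequality gives
$$\frac{m^2}{n}\le\sum_v\operatorname{indeg}(v)^2=\sum_{i,j}|U_i\cap U_j| . \tag{2}$$
Observation 4 implies the following.

$(*)$ If $u$ precedes $v\in U_j$ on $P_j$, then every shortest $u$-$v$-path ends with an edge of color $j$.

In particular, for $i\ne j$, the paths $P_i$ and $P_j$ visit $U_i\cap U_j$ in opposite orders.

Fix $i$ and build a directed graph $D_i$ on $U_i$. For each $j\ne i$, join each vertex $u\in U_i\cap U_j$ to the next vertex $v\in U_i\cap U_j$ on $P_j$, if there is one. This edge gets label $j$ and weight $\operatorname{dist}(u,v)\le nW$. All edges run against $P_i$, so $D_i$ is a DAG. By $(*)$, no edge is created twice.

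The edges with label $j$ form a path. We claim that it is the only shortest path between its ends in $D_i$. Any such shortest path expands to a shortest path in $H$, so by $(*)$ its last edge has label $j$. Removing this edge and repeating the argument proves the claim.

Thus $D_i$ is a minimal preserver for at most $p$ pairs. By Theorem 1, for some $\Lambda=\log^{O(1)}(2nW)$,
$$\sum_{j\ne i}\big(|U_i\cap U_j|-1\big)\le\Lambda\big(|U_i|+(|U_i|\,p)^{2/3}\big).$$
By concavity, $\sum_i|U_i|^{2/3}\le p^{1/3}m^{2/3}$. So (2) yields
$$m^2/n\le m+p^2+\Lambda(m+pm^{2/3}).$$
It follows that $m=O(\Lambda n+n^{1/2}p+(\Lambda np)^{3/4})$. ∎

## 6 Unrestricted Weights

With real weights, the number of orders of magnitude is unbounded, so we need exact crossings. We find them in copies of $K_{3,3}$, after splitting $H$ into small dense pieces.

It suffices to treat directed graphs. Indeed, replace each edge of a minimal undirected preserver by two opposite edges. Any preserver of the resulting graph keeps at least one of the two.

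### 6.1 Small Separators

For a vertex set $U$, let $p(U)$ be the number of colors of edges with both ends in $U$. The next proof uses region growing [11] and the choice between in-balls and out-balls known from directed low-diameter decompositions [3].

**Lemma 12.** *Every set $U$ of $N\ge2$ vertices can be split into two parts, each of size at least $N/32$, with $O(k\,p(U))$ edges between them.*

*Proof.* Let $d$ be the distance in $H$, truncated at a number larger than the total edge weight. Then $d$ is finite and satisfies the triangle inequality. Let $B^+(x,r)$ and $B^-(x,r)$ be the sets of $v\in U$ with $d(x,v)\le r$ and $d(v,x)\le r$, respectively.

Choose $r$ minimal such that, for some $x\in U$, both balls have more than $3N/4$ vertices. Then $r>0$. Put $Q(t):=B^+(x,t)\cap B^-(x,t)$ and $\delta:=r/(2k)$. We first find sets $Y,Z\subseteq U$, each of size at least $N/32$, such that

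- $d(y,y')\le4r$ for all $y,y'\in Y$, and
- every $z\in Z$ satisfies $d(Y,z)>\delta$ or $d(z,Y)>\delta$.

If $|U\setminus Q(2r)|\ge N/32$, take $Y:=Q(r)$ and $Z:=U\setminus Q(2r)$.

Otherwise, we use the minimality of $r$. Each $z\in U$ has $|B^+(z,r/2)|\le3N/4$ or $|B^-(z,r/2)|\le3N/4$. By symmetry, assume that the first alternative holds for at least $N/2$ vertices, and call these vertices *light*.

Initially, no vertex is marked. While fewer than $N/8$ vertices are marked, choose an unmarked light vertex $z$, and let $R_t$ be the set of unmarked vertices in $B^+(z,t\delta)$. Since $2^k>n$, some integer $0\le t<k$ has $|R_{t+1}|\le2|R_t|$. Call the vertices of $R_t$ *inner*, and mark those of $R_{t+1}$.

Each round marks at most $3N/4$ vertices. So at the end, the set $Z$ of unmarked vertices has size at least $N/8$, and there are at least $N/16$ inner vertices. Every inner vertex $y$ satisfies $d(y,Z)>\delta$. Let $Y$ consist of the inner vertices in $Q(2r)$. Then $|Y|\ge N/32$, as required.

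Now choose $\theta\in[0,\delta]$ uniformly at random. Let $A_\theta$ be the set of vertices $v$ of $H$ with
$$d(Y,v)\le\theta\quad\text{and}\quad d(v,Y)\le\theta .$$
It contains $Y$ and avoids $Z$. We show that, in expectation, each $P_i$ has $O(k)$ edges with exactly one end in $A_\theta$.

Let $P'$ be the smallest subpath of $P_i$ containing all its vertices in $A_\delta$. Its length is at most $4r+2\delta\le5r$. At most two of the edges in question lie outside $P'$.

Along an edge $e$, the first condition turns from true to false with probability at most $w(e)/\delta$. The second condition turns from false to true with probability at most $w(e)/\delta$. For each condition, changes in the two directions alternate along $P'$. So the expected total number of changes is $O(1+r/\delta)=O(k)$.

Summing over the $p(U)$ relevant colors shows that some $A_\theta\cap U$ gives the desired split. ∎

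### 6.2 Triple Crossings

A *block* is a subgraph of $H$ whose vertices are split into a left and a right side, whose edges all point from left to right, and whose edges have distinct colors.

**Lemma 13.** *A family of vertex-disjoint blocks contains at most $p^3$ copies of $K_{3,3}$ in total.*

*Proof.* Choose a heaviest perfect matching in each copy. Any two edges $(u,v)$ and $(x,y)$ of this matching satisfy
$$w(uy)+w(xv)\le w(uv)+w(xy). \tag{3}$$
We show that different copies have different sets of three matching colors. Within one block, the colors determine the matching and hence the copy.

Suppose that copies in two different blocks have the same three colors. Each of the three corresponding paths visits its two matching edges in one of two orders. So two of these paths, $P_i$ and $P_j$, agree on the order. Let $(u,v)\in P_i$ and $(x,y)\in P_j$ be their edges in the earlier copy. Let $(u',v')\in P_i$ and $(x',y')\in P_j$ be their edges in the later copy. Consider the walks
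$$P_i[s_i,u],\ (u,y),\ P_j[y,x'],\ (x',v'),\ P_i[v',t_i]$$
and
$$P_j[s_j,x],\ (x,v),\ P_i[v,u'],\ (u',y'),\ P_j[y',t_j].$$
By (3), their total length is at most that of $P_i$ and $P_j$. Hence both are shortest paths. The first enters $v'$ from $x'\ne u'$, which contradicts Observation 4. ∎

We use the following standard supersaturation bound [9]. There are constants $c_0,C_0>0$ such that every graph with $\nu$ vertices and $\eta\ge C_0\nu^{5/3}$ edges contains at least $c_0\eta^9/\nu^{12}$ copies of $K_{3,3}$.

*Proof of Theorem 3.* Apply Lemma 12 recursively until all parts are single vertices. The recursion has depth $O(k)$, and each edge is cut exactly once. Let $N:=Cnpk^2/m$ for a large constant $C$.

At each depth, at most $n/N$ sets have more than $N$ vertices. Splitting all such sets cuts $O(k^2pn/N)$ edges in total, which is at most $m/2$. Hence, at some depth, $\Omega(m/k)$ edges are cut while splitting sets of size at most $N$. These sets $U$ are disjoint, and Lemma 12 shows that $\sum_Up(U)=\Omega(m/k^2)$.

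In each such $U$, keep one edge of each color. Then choose a split into a left and a right side for which at least a quarter of these edges point from left to right. This yields vertex-disjoint blocks of size at most $N$, with $m'=\Omega(m/k^2)$ edges in total.

Put $D:=m'/(2n)$. If $D<C_0N^{2/3}$, then $m=\tilde O(n(np/m)^{2/3})$, that is, $m=\tilde O(np^{2/5})$.

Otherwise, consider the blocks whose numbers $\nu$ of vertices and $\eta$ of edges satisfy $\eta\ge D\nu$. Together they have at least $m'/2$ edges. Each satisfies $\eta\ge C_0\nu^{5/3}$, so it contains at least $c_0\eta^9/\nu^{12}\ge c_0\eta D^8/N^4$ copies of $K_{3,3}$. Lemma 13 now gives $m'D^8/N^4=O(p^3)$. Substituting for $m'$, $D$, and $N$ yields $m^{13}=\tilde O(n^{12}p^7)$. ∎

## 7 A Lower Bound with Small Weights

The lower bound is due to Coppersmith and Elkin [8]. We give a version on the standard point–line grid in which the size of the weights is explicit.

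**Proposition 14.** *For $n^{1/2}\le p\le n^2/16$, there is an undirected graph with at most $n$ vertices, integer weights at most $n^2$, and at most $p$ pairs, for which every preserver has $\Omega(n^{2/3}p^{2/3})$ edges. The same holds for DAGs.*

*Proof.* Let $\ell:=\lfloor(n^2/(16p))^{1/3}\rfloor$ and $b:=\lfloor(4p^2/n)^{1/3}\rfloor$. Both are positive. The vertices are the integer points $(t,x)$ with $0\le t\le\ell$ and $0\le x<2\ell b$. There are at most $4\ell^2b\le n$ of them.

For each integer $0\le d<b$, join $(t,x)$ to $(t+1,x+d)$, when both exist, by an edge of weight $\ell b^2+d^2\le2p$. The pairs are $((0,a),(\ell,a+\ell d))$ for integers $0\le a<\ell b$ and $0\le d<b$. There are $\ell b^2\le p$ pairs.

The straight path of a pair has length less than $(\ell+1)\ell b^2$. So every shortest path of this pair has exactly $\ell$ edges. By strict convexity of $d\mapsto d^2$, the straight path is the only shortest one. An edge of a straight path determines $a$ and $d$, so these paths are edge-disjoint. Thus every preserver has at least $\ell^2b^2=\Omega((np)^{2/3})$ edges.

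For DAGs, direct all edges towards larger $t$. ∎

## 8 Conclusion

We determined the worst-case size of distance preservers, up to a factor $O(\log^2n)$, for undirected graphs and DAGs with polynomially bounded integer weights. Two gaps remain.

First, we do not know whether Theorem 1 holds without any dependence on $W$. The main obstacle is Lemma 9, which pays separately for each order of magnitude of the jump.

Second, Lemmas 7 and 10 rely on symmetric distances. It remains open whether general directed graphs obey the Szemerédi–Trotter bound, and even whether they have linear-size preservers for $p=n^{1/2}$.

## References

[1] M. Aigner and G. M. Ziegler. *Proofs from THE BOOK*. Springer, 6th edition, 2018.

[2] M. Bentert, A. Nichterlein, M. Renken, and P. Zschoche. Using a geometric lens to find $k$ disjoint shortest paths. In *Proc. ICALP*, 2021.

[3] A. Bernstein, D. Nanongkai, and C. Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. In *Proc. FOCS*, 2022.

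[4] G. Bodwin. On the structure of unique shortest paths in graphs. In *Proc. SODA*, 2019. arXiv:1804.09745.

[5] G. Bodwin. New results on linear size distance preservers. *SIAM Journal on Computing*, 50(2), 2021. arXiv:1605.01106.

[6] G. Bodwin and V. Vassilevska Williams. Better distance preservers and additive spanners. *ACM Transactions on Algorithms*, 17(4), 2021. arXiv:1505.05599.

[7] Y. Chen, Y. Chen, Z. Tan, and M. Yang. Improved bounds on distance preservers. arXiv:2611.05878, 2026.

[8] D. Coppersmith and M. Elkin. Sparse sourcewise and pairwise distance preservers. *SIAM Journal on Discrete Mathematics*, 20(2), 2006.

[9] P. Erdős and M. Simonovits. Supersaturated graphs and hypergraphs. *Combinatorica*, 3, 1983.

[10] G. Hoppenworth, Y. Xu, and Z. Xu. New separations and reductions for directed preservers and hopsets. arXiv:2411.08151, 2024.

[11] T. Leighton and S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. *Journal of the ACM*, 46(6), 1999.

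[12] L. A. Székely. Crossing numbers and hard Erdős problems in discrete geometry. *Combinatorics, Probability and Computing*, 6(3), 1997.

[13] E. Szemerédi and W. T. Trotter. Extremal problems in discrete geometry. *Combinatorica*, 3, 1983.
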